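\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}

\title{The Fattorini Criterion for General Semigroups:\\ Approximate Controllability, Stabilizability and Control Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Badra and Takahashi showed that Fattorini's criterion decides the approximate controllability and the stabilizability of parabolic systems $y'=Ay+Bu$ with discrete spectrum. We treat arbitrary strongly continuous semigroups on Hilbert spaces and arbitrary $B\in\LL(U,\D(A^*)')$.

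Their theorem on approximate controllability, with its count of actuators, is extended to generators with countable spectrum, and countability is shown to be optimal. For stabilization we remove every hypothesis: a decay rate $\sigma$ can be achieved if and only if the criterion holds uniformly on the half-plane $\Re\lambda\geq-\sigma$. This settles the general case left open by Kunisch, Wang and Yu.

A quantitative form of the criterion also gives null and approximate controllability in an explicit time with an optimal constant. In particular, the Russell--Weiss conjecture is true for all groups. The results on stabilization and on the control time come from one abstract Carleman inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ and $U$ be separable complex Hilbert spaces and let $A$ generate a strongly continuous semigroup $(e^{tA})$ on $H$. We study the system
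\begin{equation}\label{sys}
y'=Ay+Bu,\qquad y(0)=y_0\in H,
\end{equation}
where $B\in\LL(U,H_{-1})$ and $H_{-1}=\D(A^*)'$. Nothing more is assumed unless it is stated. The extension of $A$ to $H_{-1}$, with domain $H$, is still denoted by $A$. For $u\in L^2_{\rm loc}([0,\infty);U)$, the solution of \eqref{sys} is the continuous $H_{-1}$-valued function
\[
y(t)=e^{tA}y_0+\Phi_tu,\qquad \Phi_tu=\int_0^te^{(t-s)A}Bu(s)\,{\rm d}s .
\]
A function $y\in L^2(0,T;H)$ is the solution on $(0,T)$ exactly when it belongs to $H^1(0,T;H_{-1})$ and satisfies \eqref{sys} in $H_{-1}$. We call $B$ \emph{$L^2$-admissible} if $\Phi_T$ maps $L^2(0,T;U)$ into $H$, and we write $\Sp$ for the spectrum.

Set $E_\lambda=\ker(\lambda-A^*)$. The criterion of Fattorini \cite{Fat} reads
\begin{equation}\label{UC}\tag{UC}
E_\lambda\cap\ker B^*=\{0\}\qquad\text{for all }\lambda\in\C .
\end{equation}
We write $({\rm UC}_\sigma)$ when this is only required on $\Pi_\sigma=\{\lambda\mid\Re\lambda\geq-\sigma\}$. Badra and Takahashi \cite{BT} studied these conditions under the following hypotheses:
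\begin{enumerate}
\item[$(\mathcal H_1)$] $\Sp(A)$ consists of isolated eigenvalues of finite algebraic multiplicity;
\item[$(\mathcal H_2)$] the root vectors of $A$ are complete;
\item[$(\mathcal H_3)$] the semigroup is analytic;
\item[$(\mathcal H_4)$] the domains of the fractional powers of $A$ are complex interpolation spaces;
\item[$(\mathcal H_5)$] $B$ is unbounded of some order $\gamma<1$ with respect to $A$;
\item[$(\mathcal H_6)$] $\Sp(A)$ has no finite cluster point.
\end{enumerate}
Under $(\mathcal H_1)$--$(\mathcal H_5)$, they proved that \eqref{UC} is equivalent to approximate controllability and that $\sup_\lambda\dim E_\lambda$ actuators are necessary and sufficient \cite[Theorem 3]{BT}. Under $(\mathcal H_1)$, $(\mathcal H_3)$, $(\mathcal H_5)$ and $(\mathcal H_6)$, they proved the analogous statement for $({\rm UC}_\sigma)$ and stabilization at rate $\sigma$ \cite[Theorem 6]{BT}.

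To go beyond this framework we measure by how much the criterion holds:
\begin{equation}\label{defd}
d(\lambda)=d_B(\lambda)=\inf\Big\{\big(\|(\lambda-A^*)\varphi\|^2+\|B^*\varphi\|^2\big)^{1/2}\ \Big|\ \varphi\in\D(A^*),\ \|\varphi\|=1\Big\}.
\end{equation}
The function $d$ is $1$-Lipschitz and its zeros lie in $\Sp(A^*)$. Moreover,
\begin{equation}\label{Fredholm}
\text{if $\Ran(\lambda-A^*)$ is closed and $\dim E_\lambda<\infty$, then}\quad d(\lambda)>0\iff E_\lambda\cap\ker B^*=\{0\}.
\end{equation}
Indeed, unit vectors $\varphi_j$ with $(\lambda-A^*)\varphi_j\to0$ then satisfy $\dist(\varphi_j,E_\lambda)\to0$, so a subsequence converges in $\D(A^*)$ to a unit vector of $E_\lambda$. Hence, under $(\mathcal H_1)$, condition \eqref{UC} means that $d$ has no zero.

A family of actuators $v=(v_l)$, in $U^K$ or in $\ell^2(\mathbb N;U)$, defines the operators
\[
Vw=\sum_lw_lv_l,\qquad W_\lambda(v):\ \varphi\in E_\lambda\mapsto(BV)^*\varphi=\big((B^*\varphi,v_l)_U\big)_l .
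\]

\begin{Definition}\rm
System \eqref{sys} is \emph{approximately controllable} if $H\cap\bigcup_{T>0}\Ran\Phi_T$ is dense in $H$, and \emph{approximately controllable in time $T$} if $H\cap\Ran\Phi_T$ is dense in $H$. A family $v$ is \emph{admissible} if the pair $(A,BV)$ is approximately controllable. We speak of a \emph{$K$-dimensional control} when $v\in U^K$.
\end{Definition}

We replace $(\mathcal H_1)$--$(\mathcal H_5)$ by the two hypotheses
\begin{enumerate}
\item[$(\mathcal A_1)$] $\Sp(A)$ is at most countable;
\item[$(\mathcal A_2)$] there are integers $n(\lambda)<\infty$ such that the spaces $\ker(\lambda-A)^{n(\lambda)}$, $\lambda\in\Sp(A)$, span a dense subspace of $H$.
\end{enumerate}
They follow from $(\mathcal H_1)$ and $(\mathcal H_2)$. They allow cluster points in the spectrum, non-isolated eigenvalues and infinite multiplicities.

\begin{Theorem}\label{ThmAC}
Assume $(\mathcal A_1)$ and $(\mathcal A_2)$, and let $K\geq1$.
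\begin{enumerate}
\item System \eqref{sys} is approximately controllable if and only if \eqref{UC} holds. For this point, $(\mathcal A_1)$ may be weakened to the assumption that $d$ has at most countably many zeros.
\item It is approximately controllable by a $K$-dimensional control if and only if \eqref{UC} holds and $\dim E_\lambda\leq K$ for all $\lambda$.
\item A family $v$ is admissible if and only if every $W_\lambda(v)$ is injective. It then remains admissible after orthogonal projection onto the closed span of the spaces $B^*E_\lambda$.
\item Under \eqref{UC}, the admissible families contain a dense $G_\delta$ subset of $\ell^2(\mathbb N;U)$. Under the conditions of point 2, they form a dense $G_\delta$ subset of $U^K$.
\item Under \eqref{UC}, the states $\Phi_Tu$ with $T>0$ and $u\in C_c^\infty((0,T);U)$ are dense in $\D(A)$ for the graph norm. If the semigroup is analytic, any single $T>0$ suffices.
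\end{enumerate}
\end{Theorem}

By point 5, this covers the norms and the fixed times used in \cite[Theorem 3]{BT}. The hypotheses are optimal in the sense of Proposition \ref{PropOpt}: in particular, every uncountable closed set contains the spectrum of a counterexample.

Our principal result concerns stabilization and has no hypothesis.

\begin{Definition}\rm
The pair $(A+\sigma,B)$ is \emph{stabilizable} if, for some $F\in\LL(H,U)$, the part of $A+BF$ in $H$ generates a strongly continuous semigroup with growth bound less than $-\sigma$. A family $v$ is \emph{admissible for stabilization} if $(A+\sigma,BV)$ is stabilizable.
\end{Definition}

\begin{Theorem}\label{ThmStab}
Let $A$ be any generator, $B\in\LL(U,H_{-1})$ and $\sigma\in\R$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] $\inf_{\lambda\in\Pi_\sigma}d(\lambda)>0$.
\item[\rm(b)] For every $y_0\in H$ there is a control such that $e^{\sigma t}u\in L^2(0,\infty;U)$ and $e^{\sigma t}y\in L^2(0,\infty;H)$.
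\item[\rm(c)] There are $T,C>0$ and $\mathcal F\in\LL(H,L^2(0,T;U))$ such that, for every $y_0\in H$, the control $u=\mathcal Fy_0$ gives
\[
\|y\|_{L^2(0,T;H)}\leq C\|y_0\|,\qquad y(T)\in H,\qquad \|y(T)\|\leq\tfrac12e^{-\sigma T}\|y_0\| .
\]
\end{enumerate}
If $B\in\LL(U,H)$, they are also equivalent to the stabilizability of $(A+\sigma,B)$.
\end{Theorem}

\begin{Remark}\rm
Property (c) is stabilization by a sampled feedback, which makes sense for every $B$. For $L^2$-admissible $B$, property (b) is the finite cost condition. It is known to be equivalent to stabilization by a continuous-time feedback that may be unbounded (see \cite{FLT} and \cite[Section 1.2]{KWY}). For $B=0$, Theorem \ref{ThmStab} is the Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN}, so it does not extend to general Banach spaces.
\end{Remark}

Bounded feedbacks for unbounded $B$, and a count of actuators, are available under the condition
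\begin{enumerate}
\item[$(\mathcal R_\sigma)$] $(\lambda-A)^{-1}$ exists and is uniformly bounded on $\Pi_\sigma$ outside a compact set.
\end{enumerate}
Every analytic semigroup satisfies it.

\begin{Theorem}\label{ThmPar}
Assume $(\mathcal R_\sigma)$, and let $K\geq1$.
\begin{enumerate}
\item The pair $(A+\sigma,B)$ is stabilizable if and only if $d$ has no zero in $\Pi_\sigma$.
\item It is stabilizable by a $K$-dimensional control if and only if $({\rm UC}_\sigma)$ holds and $\Ran(\lambda-A)$ has codimension at most $K$ in $H$ for all $\lambda\in\Pi_\sigma$.
\item In the case of point 2, a family $v\in U^K$ is admissible for stabilization if and only if $W_\lambda(v)$ is injective for all $\lambda\in\Pi_\sigma$. These families form a dense open subset of $U^K$.
\end{enumerate}
\end{Theorem}

In view of \eqref{Fredholm}, this contains \cite[Theorem 6]{BT}. Without $(\mathcal R_\sigma)$, multiplicities no longer count the actuators (Remark \ref{RemK}).

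The last theorem gives controllability in a prescribed time, with no assumption on the spectrum or on the regularity of the semigroup.

\begin{Theorem}\label{ThmTime}
Let $\rho:\R\to(0,\infty)$ and $m:[0,\infty)\to[1,\infty)$ be continuous, with $m$ nondecreasing and
\[
T_\rho:=2\int_\R\frac{{\rm d}s}{\rho(s)^2}<\infty,\qquad\int_1^\infty\frac{\log m(r)}{r^2}\,{\rm d}r<\infty .
\]
Assume that
\begin{equation}\label{QF}
\rho(\Re\lambda)^2\|\varphi\|^2\leq\|(\lambda-A^*)\varphi\|^2+m(|\Re\lambda|)^2\|B^*\varphi\|^2\qquad(\lambda\in\C,\ \varphi\in\D(A^*)).
\end{equation}
Then \eqref{sys} is null controllable in every time $T>T_\rho$, that is, $\Ran e^{TA}\subset\Ran\Phi_T$. If $e^{TA}$ has dense range, as it does under $(\mathcal H_3)$ or $(\mathcal A_2)$, the system is also approximately controllable in time $T$. In both conclusions, the factor $2$ in $T_\rho$ cannot be replaced by a smaller one.
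\end{Theorem}

\begin{Corollary}\label{CorRW}
Let $B$ be $L^2$-admissible.
\begin{enumerate}
\item Assume that the operators $e^{tA}$ are onto, as they are for a group. Then \eqref{sys} is exactly controllable in some time if and only if $\inf_\C d>0$.
\item Assume that $(e^{tA})$ is exponentially stable and that, for some $\kappa>0$,
\begin{equation}\label{RW}
\kappa^2(\Re\lambda)^2\|\varphi\|^2\leq\|(\lambda-A^*)\varphi\|^2+|\Re\lambda|\,\|B^*\varphi\|^2\qquad(\Re\lambda<0,\ \varphi\in\D(A^*)).
\end{equation}
Then \eqref{sys} is null controllable in some time. It is exactly controllable if the operators $e^{tA}$ are onto.
\end{enumerate}
\end{Corollary}

\medskip
Condition \eqref{UC} appears in \cite{Fat} and, for matrices, in \cite{Hau}. That analyticity and the order of $B$ are inessential for point 1 of Theorem \ref{ThmAC} was already known under $(\mathcal H_1)$: see the remarks in \cite{BT}, and \cite{Ol14} for compact resolvents. The new features of Theorem \ref{ThmAC} are the spectral hypothesis and its optimality. Its proof borrows the isolated point argument of the countable spectrum stability theorem \cite{LV}, and the genericity argument follows \cite{BT}. In another direction, Duprez and Olive \cite{DO} and Olive \cite{Ol26} show that \eqref{UC} decides exact and null controllability once these hold up to finite dimensional spaces.

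For $L^2$-admissible $B$, the necessity of (a) in Theorem \ref{ThmStab} is known \cite{WR,KWY}. Its sufficiency was known for bounded generators \cite{KT} and for skew-adjoint ones \cite{Liu,ZY}. The closest work is that of Kunisch, Wang and Yu \cite{KWY}. They prove sufficiency when the semigroup is uniformly bounded, and when it splits into an exponentially stable part and a part with bounded generator. To our knowledge the general case was open, even for bounded $B$. Property (c) is a dual form of the weak observability inequality of \cite{TWX}. The fact that finite dimensional bounded controls force a finite unstable spectrum, which reappears in Theorem \ref{ThmPar}, is classical \cite{JN}.

Russell and Weiss \cite{RW} conjectured that \eqref{RW} implies exact controllability. Jacob and Zwart disproved this in general \cite{JZ04} and proved it for groups satisfying a growth condition \cite{JZ09}. Corollary \ref{CorRW} removes that condition, and shows that null controllability always follows. Haak and Schwenninger \cite{HS} have recently proved the conjecture for bounded analytic semigroups with lower square function estimates; they also describe related work of Daun and Jacob. Theorem \ref{ThmTime} is only a sufficient condition. It does not contain the results of Duyckaerts and Miller \cite{DM}, who need weaker resolvent conditions when $A$ is normal and the semigroup is analytic.

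Passing from a resolvent inequality to the time domain by a cut-off and Plancherel's theorem goes back to Burq and Zworski \cite{BZ} and Miller \cite{Mil}, for unitary groups. The proof in \cite{HS} also combines Plancherel's theorem with kernels of Gamma type having a large parameter. Our device is to average over all vertical lines, with cut-offs whose squares form an exponential family of probability densities. As in the IMS localization formula, the cross terms cancel. The remaining error is a variance, which can be computed or bounded by the Brascamp--Lieb inequality \cite{BL}.

\medskip
Section \ref{secAC} proves Theorem \ref{ThmAC} and discusses its hypotheses. Section \ref{secStab} proves Theorems \ref{ThmStab} and \ref{ThmPar} and treats a convection--diffusion equation on $\R^n$. Section \ref{secTime} proves Theorem \ref{ThmTime} and Corollary \ref{CorRW}. The Carleman inequality is established in the Appendix, which is independent of the other sections. Throughout, $\mu$ is a fixed real number larger than the growth bound of $(e^{tA})$, and scalar products are linear in the first variable.

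\section{Approximate controllability}\label{secAC}

\subsection{Proof of Theorem \ref{ThmAC}}

Let $X_T=\{\Phi_Tu\mid u\in C_c^\infty((0,T);U)\}$ and $X=\bigcup_{T>0}X_T$. For such controls, an integration by parts gives $\Phi_Tu=(\mu-A)^{-1}\Phi_T(\mu u-u')$. Using this twice, we get $X\subset\D(A)$. Delaying a control shows that $X_T$ increases with $T$, and extending it by zero shows that $e^{tA}X\subset X$. Thus $X$ is an invariant subspace. We shall use
\begin{equation}\label{dual}
\langle\Phi_Tu,\varphi\rangle=\int_0^T\big(u(s),B^*e^{(T-s)A^*}\varphi\big)_U\,{\rm d}s\qquad(\varphi\in\D(A^*)).
\end{equation}

\paragraph{Proof of point 1.}
By \eqref{dual}, a vector of $E_\lambda\cap\ker B^*$ annihilates every $\Phi_Tu$. Hence \eqref{UC} is necessary.

Conversely, assume \eqref{UC}, $(\mathcal A_2)$, and that $d$ has at most countably many zeros. The space $N=X^\perp$ is closed and invariant under $(e^{tA^*})$. Suppose that $N\neq\{0\}$. Let $G$ be the generator of the restricted semigroup, that is, the restriction of $A^*$ to $N\cap\D(A^*)$. For $\varphi\in\D(G)$, \eqref{dual} shows that the continuous function $B^*e^{tA^*}\varphi$ vanishes identically. Therefore
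\begin{equation}\label{Gd}
B^*\varphi=0\quad\text{and}\quad\|(\lambda-G)\varphi\|\geq d(\lambda)\|\varphi\|\qquad(\varphi\in\D(G),\ \lambda\in\C).
\end{equation}
Boundary points of $\Sp(G)$ are approximate eigenvalues, hence zeros of $d$. So the boundary of $\Sp(G)$ is at most countable. If $\Sp(G)$ had an interior point, uncountably many horizontal lines would meet both $\Sp(G)$ and its complement, and each would contain a boundary point. Thus $\Sp(G)$ equals its boundary and is at most countable.

Next, let $M\subset N$ be a closed invariant subspace, with generator $G_M$. We claim that
\begin{equation}\label{orth}
\overline\lambda\notin\Sp(G_M)\quad\Longrightarrow\quad M\perp\ker(\lambda-A)^j\quad\text{for all }j .
\end{equation}
Indeed, every $\varphi\in M$ can then be written as $(\overline\lambda-A^*)^j\psi$, and $(x,\varphi)=((\lambda-A)^jx,\psi)=0$ for $x\in\ker(\lambda-A)^j$.

By \eqref{orth} and $(\mathcal A_2)$, the set $\Sp(G)$ is not empty. It is closed and countable, so by Baire's theorem it has an isolated point $\overline\lambda_0$. Let $N_0\neq\{0\}$ be the range of the corresponding Riesz projection. Then $N_0\subset\D(G)$, and the restriction $G_0$ of $G$ to $N_0$ is bounded with spectrum $\{\overline\lambda_0\}$.

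For $\varphi\in N_0$, put $\psi=(\overline\lambda_0-G_0)^{n(\lambda_0)}\varphi\in N_0$. By \eqref{orth}, $\psi$ is orthogonal to $\ker(\lambda-A)^{n(\lambda)}$ for $\lambda\neq\lambda_0$. By its definition, it is also orthogonal to $\ker(\lambda_0-A)^{n(\lambda_0)}$. So $\psi=0$ by $(\mathcal A_2)$. Hence $\overline\lambda_0-G_0$ is nilpotent and $G$ has an eigenvector. With \eqref{Gd}, this contradicts \eqref{UC}. We conclude that $X$ is dense in $H$.

\paragraph{Proof of point 3.}
Apply point 1 to $BV$. For this operator, \eqref{UC} says that each $W_\lambda(v)$ is injective. The projection in the statement does not change $W_\lambda(v)$.

\paragraph{Proof of points 2 and 4.}
If $W_\lambda(v):E_\lambda\to\C^K$ is injective, then $\dim E_\lambda\leq K$ and $B^*$ is injective on $E_\lambda$. Conversely, assume these two properties and let $\varphi_1,\dots,\varphi_\ell$ be a basis of $E_\lambda$. The set $\mathcal O_\lambda$ of the $v\in U^K$ with $W_\lambda(v)$ injective is open. To see that it is dense, fix $v$ and consider, for real $t$,
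\[
\det\big((B^*\varphi_k,\,v_l+tB^*\varphi_l)_U\big)_{1\leq k,l\leq\ell}.
\]
This is a polynomial in $t$ whose leading coefficient is a nonzero Gram determinant. So it does not vanish for small $t\neq0$. Only countably many $E_\lambda$ are nontrivial, and hence $\bigcap_\lambda\mathcal O_\lambda$ is a dense $G_\delta$ set.

In $\ell^2(\mathbb N;U)$, every family with dense span in $U$ is admissible under \eqref{UC}. Let $(e_i)$ be dense in $U$. These families form the intersection over $i$ and $j$ of the open sets $\{v\mid\dist(e_i,{\rm span}\,v)<1/j\}$. Each of these sets is dense, as one sees by replacing a remote term of $v$ by a small multiple of $e_i$.

\paragraph{Proof of point 5.}
The subspace $X\subset\D(A)$ is dense in $H$ and invariant, so it is a core for $A$ \cite[Proposition II.1.7]{EN}. Suppose that the semigroup is analytic, and let $\Lambda$ be a continuous linear form on $\D(A)$ that vanishes on $X_T$. For $x\in U$, the function $t\mapsto\Lambda(e^{tA}Bx)$ is analytic on $(0,\infty)$ and vanishes on $(0,T)$. It therefore vanishes identically. So $\Lambda$ vanishes on $X$, and $\Lambda=0$. \qed

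\subsection{Remarks on the hypotheses}

\begin{Proposition}\label{PropOpt}
In each of the following situations, some pair $(A,B)$ satisfies \eqref{UC} and is not approximately controllable.
\begin{enumerate}
\item $(\mathcal A_2)$ holds, $A$ is bounded, and $\Sp(A)$ lies in a prescribed uncountable closed set $S\subset\C$.
\item $(\mathcal A_1)$ holds and the root vectors, of unrestricted order, are complete.
\item $A$ is any prescribed generator that satisfies $(\mathcal H_1)$ but not $(\mathcal H_2)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
1. Choose a nonempty compact set $Q\subset\{\overline\lambda\mid\lambda\in S\}$ without isolated points. Let $H$ be the space of restrictions to $Q$ of functions in the Sobolev space $H^2(\R^2)$, with the quotient norm. Let $A^*$ be the multiplication by the complex variable $z$. Smooth compactly supported functions multiply $H^2(\R^2)$, so $A^*$ is bounded and $\Sp(A^*)\subset Q$. The evaluation at a point of $Q$ is continuous, and it is represented by an eigenvector of $A$. These eigenvectors are complete. An eigenvector of $A^*$ would be a continuous function on $Q$ supported at one point, so there is none. Thus \eqref{UC} holds with $B=0$.

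2. On $\ell^2(\mathbb N)$, take $Ae_0=0$, $Ae_j=e_{j-1}/j$ for $j\geq1$, and $B=0$. Then $\Sp(A)=\{0\}$, every $e_j$ is a root vector, and $A^*$ is injective.

3. Let $B$ be the orthogonal projection onto the closed span of the root vectors. This proper invariant subspace contains every $\Phi_Tu$. If $\varphi\in E_{\overline\lambda}\cap\ker B^*$ and $P$ is the Riesz projection of $A$ at $\lambda$, then $\varphi\perp\Ran P$. Hence $\varphi=P^*\varphi=0$.
\end{proof}

\section{Stabilizability}\label{secStab}

\subsection{Proof of Theorem \ref{ThmStab}}

Multiplying $y$ and $u$ by $e^{\sigma t}$ reduces the proof to $\sigma=0$.

\paragraph{Proof that (a) implies (c).}
Since $d$ is Lipschitz, it is bounded below on $\Pi_{2\epsilon}$ for some $\epsilon>0$. The Hille--Yosida estimate gives $d(\lambda)\geq c(\Re\lambda-\mu)$ for $\Re\lambda>\mu$. Setting $\widetilde A=A+2\epsilon$, we obtain $\kappa>0$ such that
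\[
\kappa^2(\Re\lambda)^2\|\varphi\|^2\leq\|(\lambda-\widetilde A^*)\varphi\|^2+\|B^*\varphi\|^2\qquad(\Re\lambda>0,\ \varphi\in\D(A^*)).
\]
Fix an integer $k\geq1$ with $\kappa^2(k+1)>4$. We use the Appendix for $\widetilde A$, with
\[
I=(0,\infty),\qquad{\rm d}\nu=s^{k-1}\mathbf 1_{\{s>0\}}\,{\rm d}s,\qquad\rho(s)=\kappa|s|,\qquad b=1.
\]
The moments of the Gamma distribution give
\[
Z(t)=\frac{\Gamma(k)}{(2t)^k},\qquad\E_t[s^2]=\frac{k(k+1)}{4t^2},\qquad\Var_t=\frac k{4t^2}.
\]
Consequently $\E_t[\rho^2]-4\Var_t=k\big(\kappa^2(k+1)-4\big)/(4t^2)>0$, and Corollary \ref{CorDual} applies.

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $f=-\chi'e^{t\widetilde A}y_0$. We obtain a pair $(w,\widetilde u)$, depending linearly on $y_0$, such that
\[
w'=\widetilde Aw+B\widetilde u+f,\qquad\int_0^\infty t^{-k}\big(\|w\|^2+\|\widetilde u\|^2\big)\,{\rm d}t\leq C\|y_0\|^2 .
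\]
In particular $w\in H^1(0,1;H_{-1})$. Since $t^{-k}$ is not integrable at $0$, we must have $w(0)=0$. Therefore
\[
y=e^{-2\epsilon t}\big(\chi e^{t\widetilde A}y_0+w\big),\qquad u=e^{-2\epsilon t}\widetilde u
\]
solve \eqref{sys}, and
\begin{equation}\label{decay}
\int_0^\infty e^{2\epsilon t}\big(\|y\|^2+\|u\|^2\big)\,{\rm d}t\leq C\|y_0\|^2 .
\end{equation}
For $T>1$, let $\theta(t)=\min(1,T-t)$ on $[0,T]$, and set $\mathcal Fy_0=\theta u$. The corresponding solution is
\[
\theta(t)y(t)-\int_0^t\theta'(s)e^{(t-s)A}y(s)\,{\rm d}s .
\]
Its norm in $L^2(0,T;H)$ is at most $C_T\|y_0\|$. Its value at time $T$ is $\int_{T-1}^Te^{(T-s)A}y(s)\,{\rm d}s\in H$. By \eqref{decay}, this vector has norm at most $Ce^{-\epsilon T}\|y_0\|$, with $C$ independent of $T$. So (c) holds for large $T$.

\paragraph{Proof that (c) implies (b).}
On each interval $(jT,(j+1)T)$, use the control $\mathcal Fy(jT)$ translated in time. Then $\|y(jT)\|\leq2^{-j}\|y_0\|$, and (b) follows.

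\paragraph{Proof that (b) implies (a).}
The solutions $(y_0,y,u)$ of \eqref{sys} form a closed subspace of $H\times L^2(0,\infty;H)\times L^2(0,\infty;U)$. By (b), this subspace projects onto $H$. By the open mapping theorem, the minimum of $\int_0^\infty(\|y\|^2+\|u\|^2)\,{\rm d}t$ for a given $y_0$ is at most $C_0\|y_0\|^2$.

Take the minimizer and let $J(t)=\int_t^\infty(\|y\|^2+\|u\|^2)\,{\rm d}s$. For almost every $t$ we have $y(t)\in H$, and the tail of the minimizer is optimal for the initial state $y(t)$. Hence $J(t)\leq C_0\|y(t)\|^2\leq-C_0J'(t)$ almost everywhere. It follows that $J(t)\leq C_0e^{-t/C_0}\|y_0\|^2$, and so
\[
\int_0^\infty\big(\|y\|^2+\|u\|^2\big)^{1/2}\,{\rm d}t\leq\sum_{j\geq0}J(j)^{1/2}\leq C_1\|y_0\| .
\]
For $\Re\lambda\geq0$ and $\varphi\in\D(A^*)$, the function $e^{-\overline\lambda t}\langle y(t),\varphi\rangle$ thus belongs to $W^{1,1}(0,\infty)$. Integrating its derivative gives
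\[
(y_0,\varphi)=\int_0^\infty e^{-\overline\lambda t}\Big[\big(y,(\lambda-A^*)\varphi\big)-(u,B^*\varphi)_U\Big]\,{\rm d}t .
\]
The choice $y_0=\varphi$ yields $d(\lambda)\geq1/C_1$.

\paragraph{Bounded feedbacks.}
Stabilizability implies (b) for every $B$. If $B$ is bounded and (b) holds, the minimizer above is given by a feedback $F\in\LL(H,U)$ \cite[Theorem 6.2.4]{CZ}. All trajectories of $A+BF$ are then square integrable. By Datko's lemma \cite[Lemma 5.1.2]{CZ}, this semigroup is exponentially stable. \qed

\subsection{Proof of Theorem \ref{ThmPar}}

\paragraph{Proof of point 1.}
Necessity follows from Theorem \ref{ThmStab}. For the converse, let $B_1=(\mu-A)^{-1}B\in\LL(U,H)$. The identity
\[
B^*\varphi=(\mu-\lambda)B_1^*\varphi+B_1^*(\lambda-A^*)\varphi
\]
shows that every zero of $d_{B_1}$ is a zero of $d_B$. So $d_{B_1}$ is continuous and positive on $\Pi_\sigma$. By $(\mathcal R_\sigma)$, it is bounded below there. Theorem \ref{ThmStab} provides $F_1\in\LL(H,U)$ such that $A+B_1F_1$ has growth bound less than $-\sigma$.

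Put $F=F_1(\mu-A)^{-1}\in\LL(H_{-1},U)$. On $H_{-1}$, with domain $H$, we have
\[
A+BF=(\mu-A)(A+B_1F_1)(\mu-A)^{-1}.
\]
This operator generates a semigroup on $H_{-1}$ with the same growth bound. The restriction of a semigroup to the domain of its generator is similar to that semigroup. Here the domain is $H$, and the graph norm is equivalent to the norm of $H$ by the closed graph theorem. Thus $F$ stabilizes $(A+\sigma,B)$.

\paragraph{Proof of points 2 and 3.}
Let $v\in U^K$ be admissible for stabilization, and let $\lambda\in\Pi_\sigma$. Then $d_{BV}(\lambda)>0$. So $W_\lambda(v)$ is injective, which gives $({\rm UC}_\sigma)$ and $\dim E_\lambda\leq K$. Moreover, $\lambda-A^*$ is bounded below on $\ker(BV)^*$, a closed subspace of $\D(A^*)$ of finite codimension. Hence it has closed range, and $\Ran(\overline\lambda-A)=E_\lambda^\perp$ has codimension at most $K$.

Conversely, assume the conditions of point 2. The range of a closed operator is closed if it has finite codimension. So $\lambda-A$ is semi-Fredholm for all $\lambda\in\Pi_\sigma$. This set is connected and contains points of the resolvent set, so the spectrum of $A$ is discrete in it \cite[Chapter IV, \S5]{Kato}. By $(\mathcal R_\sigma)$, the set $\Sp(A)\cap\Pi_\sigma$ is finite.

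Point 1 and \eqref{Fredholm}, applied to $BV$, now show that $v$ is admissible for stabilization exactly when $W_\lambda(v)$ is injective for all $\lambda\in\Pi_\sigma$. These families form a finite intersection of the dense open sets $\mathcal O_\lambda$ of Section \ref{secAC}. \qed

\begin{Remark}\label{RemK}\rm
Without $(\mathcal R_\sigma)$, a system with simple spectrum may need any prescribed number $p\geq2$ of actuators. Take $H=\ell^2(\mathbb Z)$, $A^*e_j=\mathrm{i}j\,e_j$, $U=\C^p$ and $B^*\varphi=\sum_j\varphi_j\beta_j$, where $(\beta_j)$ is dense in the unit sphere of $\C^p$. If $j$ is an integer nearest to $\Im\lambda$, the Cauchy--Schwarz inequality gives $\sum_{k\neq j}|\varphi_k|\leq C\|(\lambda-A^*)\varphi\|$. Also $|\varphi_j|\leq\|B^*\varphi\|+\sum_{k\neq j}|\varphi_k|$. So $\inf_\C d_B>0$, and (b) holds for every $\sigma$. But for $v\in U^K$ with $K<p$, we have $\inf_jd_{BV}(\mathrm{i}j)\leq\inf_j\|V^*\beta_j\|=0$. Thus (b) fails for $(A,BV)$ whenever $\sigma\geq0$.
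\end{Remark}

\subsection{A convection--diffusion equation in the whole space}

In the following example the generator need not be normal, and its spectrum need not be discrete. Let $H=U=L^2(\R^n)$ and
\[
A^*\varphi=\Delta\varphi+a\cdot\nabla\varphi+c\varphi,\qquad\D(A^*)=H^2(\R^n),\qquad B=\mathbf 1_\omega,
\]
with $a\in L^\infty(\R^n;\C^n)$ and $c\in L^\infty(\R^n;\C)$. The measurable set $\omega$ is assumed thick: for some cube $Q=(0,L)^n$ and some $\delta>0$, we have $|\omega\cap(k+Q)|\geq\delta$ for all $k\in L\mathbb Z^n$.

\begin{Proposition}
The pair $(A+\sigma,B)$ is stabilizable for every $\sigma$.
\end{Proposition}

\begin{proof}
The semigroup is analytic, so by Theorem \ref{ThmPar} it suffices to show that $d$ has no zero. Suppose that $\|\varphi_j\|=1$, that $f_j=(\lambda-A^*)\varphi_j$, and that $\|f_j\|+\|\mathbf 1_\omega\varphi_j\|\leq1/j$. By elliptic regularity, the functions
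\[
g_j=\sum_{|\alpha|\leq2}|\partial^\alpha\varphi_j|^2+j^2\big(|f_j|^2+\mathbf 1_\omega|\varphi_j|^2\big)
\]
are bounded in $L^1(\R^n)$. Hence $\sum_k\int e^{-|x-k|}g_j\leq C=C\sum_k\int_{k+Q}|\varphi_j|^2$. So there is $k_j$ with $\int_{k_j+Q}|\varphi_j|^2>0$ and $\int e^{-|x-k_j|}g_j\leq C\int_{k_j+Q}|\varphi_j|^2$.

Translate by $k_j$ and normalize in $L^2(Q)$. Along a subsequence, the resulting functions converge, weakly in $H^2_{\rm loc}$ and strongly in $H^1_{\rm loc}$, to some $\varphi\neq0$. The translates of $a$, $c$ and $\mathbf 1_\omega$ converge weakly-$*$ to $a_\infty$, $c_\infty$ and $h$, with $\int_Qh\geq\delta$. In the limit,
\[
\Delta\varphi+a_\infty\cdot\nabla\varphi+(c_\infty-\lambda)\varphi=0,\qquad h\varphi=0 .
\]
A solution in $H^2_{\rm loc}(\R^n)$ of $|\Delta\varphi|\leq C(|\varphi|+|\nabla\varphi|)$ that vanishes on a set of positive measure vanishes identically \cite{Reg}. This is a contradiction.
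\end{proof}

\section{Controllability in a prescribed time}\label{secTime}

\subsection{Proof of Theorem \ref{ThmTime}}

Let $T>T_\rho$. The optimality of the constant is proved in Subsection \ref{secSharp}.

\medskip\noindent{\bf Step 1. Choice of the measure.}
We have $2T>4\int_\R\rho^{-2}$, and $r^{-2}\log m(4r)$ is integrable at infinity. So there are $\eta>0$, $R\geq1$ and a continuous function $q>0$ such that
\[
q\geq\frac{4+\eta}{\rho^2}\ \text{ on }\R,\qquad q(r)\geq\frac{4\log m(4|r|)}{r^2}\ \text{ for }|r|\geq R,\qquad\int_\R q=2T .
\]
Define $\psi$ by $\psi(0)=0$ and $\psi'(s)=-\int_s^\infty q$. Then $\psi''=q$, and $\psi'$ increases from $-2T$ to $0$. We use the Appendix with
\[
I=(0,T),\qquad{\rm d}\nu=e^{-\psi(s)}\,{\rm d}s,\qquad b(s)=m(|s|).
\]
The function $Z$ is finite on $I$. Since $\psi\leq0$ on $(0,\infty)$ and $\psi(s)\leq2T|s|$ on $(-\infty,0)$, we have
\begin{equation}\label{Zlow}
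Z(t)\geq\frac1{2t}+\frac1{2(T-t)} .
\end{equation}

\medskip\noindent{\bf Step 2. The variance.}
We recall the Brascamp--Lieb inequality \cite[Theorem 4.1]{BL}. If $\Psi\in C^2(\R)$ attains its minimum and $\Psi''>0$, then the variance of the probability measure proportional to $e^{-\Psi(s)}{\rm d}s$ is at most the mean of $1/\Psi''$. With $\Psi(s)=\psi(s)+2st$, it gives $4\Var_t\leq\E_t[4/q]\leq\frac4{4+\eta}\E_t[\rho^2]$. Therefore
\[
\E_t[\rho^2]-4\Var_t\geq\frac\eta{4+\eta}\,\E_t[\rho^2],
\]
and the right-hand side has a positive lower bound on every compact subset of $I$.

\medskip\noindent{\bf Step 3. The weight of the observation.}
We claim that
\begin{equation}\label{obsw}
\E_t[b^2]\leq CZ(t)\qquad(0<t<T).
\end{equation}
The oscillation of $\psi'$ is $2T$, so $\psi(s/2+r)+\psi(s/2-r)\leq2\psi(s/2)+2T|r|$. Consequently
\[
Z(t)^2=\int_\R e^{-2st}\int_\R e^{-\psi(s/2+r)-\psi(s/2-r)}\,{\rm d}r\,{\rm d}s\geq\frac1T\int_\R e^{-2st-2\psi(s/2)}\,{\rm d}s .
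\]
On the other hand, with $\pm$ the sign of $s$,
\[
\psi(s)-2\psi(s/2)=\int_0^{|s|}\min(r,|s|-r)\,q(\pm r)\,{\rm d}r\geq0 .
\]
For $|s|\geq4R$, the part of this integral over $(|s|/4,|s|/2)$ is at least $4\log2\cdot\log m(|s|)\geq2\log m(|s|)$. Hence $b(s)^2e^{-\psi(s)}\leq m(4R)^2e^{-2\psi(s/2)}$ for all $s$. It follows that $Z(t)\E_t[b^2]\leq Tm(4R)^2Z(t)^2$, which is \eqref{obsw}.

\medskip\noindent{\bf Step 4. Conclusion.}
Let $\chi$ be smooth, equal to $1$ near $0$ and to $0$ near $T$. Apply Corollary \ref{CorDual} to $f=-\chi'e^{tA}y_0$. By \eqref{Zlow} and \eqref{obsw}, the pair $(w,u)$ that it provides satisfies
\[
\int_0^T\Big[\Big(\frac1t+\frac1{T-t}\Big)\|w\|^2+\|u\|^2\Big]{\rm d}t\leq C\|y_0\|^2 .
\]
Thus $w\in H^1(0,T;H_{-1})$ and $w(0)=w(T)=0$. The function $y=\chi e^{tA}y_0+w$ solves \eqref{sys} and vanishes at time $T$. This proves that $\Ran e^{TA}\subset\Ran\Phi_T$, which gives approximate controllability in time $T$ when $e^{TA}$ has dense range.

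Under $(\mathcal H_3)$ the range is dense, because $e^{TA^*}$ is injective by analytic continuation. Under $(\mathcal A_2)$ it is dense, because $e^{TA}$ maps each space $\ker(\lambda-A)^j$ onto itself. \qed

\subsection{Proof of Corollary \ref{CorRW}}

If $e^A$ is onto, then $\|e^{A^*}\varphi\|\geq\delta\|\varphi\|$ for some $\delta>0$. The identity
\[
e^{A^*}\varphi-e^\lambda\varphi=\int_0^1e^{\lambda s}e^{(1-s)A^*}(A^*-\lambda)\varphi\,{\rm d}s
\]
gives $(\delta-e^{\Re\lambda})\|\varphi\|\leq C|\Re\lambda|^{-1}\|(\lambda-A^*)\varphi\|$ for $\Re\lambda<0$. Together with the Hille--Yosida estimate, this shows that $d(\lambda)\geq c|\Re\lambda|$ when $|\Re\lambda|$ is large.

If moreover $\inf_\C d>0$, then \eqref{QF} holds with $\rho(s)=c'(1+|s|)$ and $m=1$. So $H=\Ran e^{TA}\subset\Ran\Phi_T$ for large $T$. Conversely, exact controllability implies (b) for every $\sigma$. By Theorem \ref{ThmStab}, $d$ is then bounded below on every $\Pi_\sigma$, and hence on $\C$. This proves point 1.

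In point 2, exponential stability gives $\|(\lambda-A^*)^{-1}\|\leq C(1+|\Re\lambda|)^{-1}$ on some $\Pi_\epsilon$ with $\epsilon>0$. With \eqref{RW}, we obtain \eqref{QF} for $\rho(s)=c(1+|s|)$ and $m(r)=(1+r)^{1/2}$. Theorem \ref{ThmTime} gives both assertions. \qed

\subsection{Optimality of the time: a transport equation}\label{secSharp}

For $L\geq1$, let $H=L^2(0,L)$, $U=\C$ and
\[
A^*\varphi=-\varphi'+x\varphi,\qquad\D(A^*)=\{\varphi\in H^1(0,L)\mid\varphi(0)=\varphi(L)\},\qquad B^*\varphi=\varphi(0).
\]
Then $A$ generates a group and $B$ is $L^2$-admissible. For $0<t<L$, the observation $B^*e^{tA^*}\varphi$ is a positive multiple of $\varphi(L-t)$. If $T<L$, every $\varphi\in C_c^\infty(0,L-T)$ is therefore orthogonal to $\Ran\Phi_T$. So the system is neither approximately nor null controllable in time $T$.

Let $\lambda=s+\mathrm{i}\xi$, $g=e^{\mathrm{i}\xi x}\varphi$ and $a(x)=s-x$. Then $\|(\lambda-A^*)\varphi\|=\|g'+ag\|$, and an integration by parts gives $2\Re(g',ag)=\|g\|^2-L|\varphi(0)|^2$. Hence
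\[
\|g'+ag\|^2=\|g'-ag\|^2+2\|g\|^2-2L|\varphi(0)|^2=\|g'\|^2+\|ag\|^2+\|g\|^2-L|\varphi(0)|^2 .
\]
Thus \eqref{QF} holds with
\[
\rho(s)^2=\max\big(2,\dist(s,[0,L])^2\big),\qquad m=\sqrt{2L},\qquad T_\rho=L+4\sqrt2 .
\]
Since $L/T_\rho\to1$ as $L\to\infty$, no factor smaller than $2$ is valid in Theorem \ref{ThmTime}.

\section{Appendix: an abstract Carleman inequality}

Let $\nu$ be a nonzero positive Borel measure on $\R$. Let $I$ be an open interval on which
\[
Z(t)=\int_\R e^{-2st}\,{\rm d}\nu(s)
\]
is finite. Then $Z$ is smooth and positive on $I$. For $t\in I$, we denote by $\E_t$ the expectation with respect to the probability measure $Z(t)^{-1}e^{-2st}{\rm d}\nu(s)$, and by $\Var_t$ the variance of $s$. Note that $Z'/Z=-2\E_t[s]$ and that $\Var_t$ is continuous in $t$.

\begin{Theorem}\label{Carleman}
Let $\rho\geq0$ and $b\geq1$ be continuous functions on $\R$, with $\E_t[b^2]$ locally bounded on $I$. Assume that, for $\nu$-almost every $s$,
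\begin{equation}\label{line}
\rho(s)^2\|\varphi\|^2\leq\|(s+\mathrm{i}\xi-A^*)\varphi\|^2+b(s)^2\|B^*\varphi\|^2\qquad(\xi\in\R,\ \varphi\in\D(A^*)).
\end{equation}
Then every $z\in C_c^1(I;\D(A^*))$ satisfies
\begin{equation}\label{Carl}
\int_I\big(\E_t[\rho^2]-4\Var_t\big)\|z\|^2\,\frac{{\rm d}t}{Z(t)}\leq\int_I\Big(\|z'+A^*z\|^2+\E_t[b^2]\,\|B^*z\|^2\Big)\frac{{\rm d}t}{Z(t)} .
\end{equation}
\end{Theorem}

\begin{proof}
Set $z_s(t)=e^{-st}z(t)/Z(t)$, extended by zero outside $I$. Apply \eqref{line} to $\varphi=\int e^{\mathrm{i}\xi t}z_s(t)\,{\rm d}t$ and integrate in $\xi$. Plancherel's theorem gives
\begin{equation}\label{Planch}
\rho(s)^2\int_I\|z_s\|^2\,{\rm d}t\leq\int_I\|-z_s'+sz_s-A^*z_s\|^2\,{\rm d}t+b(s)^2\int_I\|B^*z_s\|^2\,{\rm d}t .
\end{equation}
Since $Z'/Z=-2\E_t[s]$, we have
\[
-z_s'+sz_s-A^*z_s=\frac{e^{-st}}{Z(t)}\Big(-(z'+A^*z)+2\big(s-\E_t[s]\big)z\Big).
\]
Take the squared norm and integrate with respect to $\nu$. The cross term vanishes because $s-\E_t[s]$ has mean zero, so
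\[
\int_\R\|-z_s'+sz_s-A^*z_s\|^2\,{\rm d}\nu(s)=\frac{\|z'+A^*z\|^2+4\Var_t\|z\|^2}{Z(t)} .
\]
Integrating \eqref{Planch} with respect to $\nu$ and using Tonelli's theorem, we obtain \eqref{Carl}.
\end{proof}

\begin{Corollary}\label{CorDual}
Assume in addition that $\E_t[\rho^2]-4\Var_t$ has a positive lower bound on every compact subset of $I$. Let $I_0\subset I$ be a compact interval. Then there is a linear map $f\in L^2(I_0;H)\mapsto(w,u)$ such that $w'=Aw+Bu+f$, in the sense of $H_{-1}$-valued distributions on $I$, and
\[
\int_IZ(t)\Big(\|w\|^2+\frac{\|u\|^2}{\E_t[b^2]}\Big){\rm d}t\leq C\|f\|_{L^2(I_0;H)}^2 .
\]
\end{Corollary}

\begin{proof}
Let $Y$ be the Hilbert space of pairs $(p_1,p_2)$ with squared norm $\int_I(\|p_1\|^2+\E_t[b^2]\|p_2\|^2)Z^{-1}{\rm d}t$. Let $Y_0$ be the closure in $Y$ of the pairs $(z'+A^*z,B^*z)$ with $z\in C_c^1(I;\D(A^*))$. By \eqref{Carl}, the map
\[
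(z'+A^*z,B^*z)\mapsto-\int_{I_0}(f,z)\,{\rm d}t
\]
is well defined and extends to an antilinear form on $Y_0$ of norm at most $C\|f\|$. Let $(p_1,p_2)\in Y_0$ be its Riesz representative, which depends linearly on $f$. The functions $w=p_1/Z$ and $u=\E_t[b^2]\,p_2/Z$ satisfy the announced estimate, and
\[
\int_I\Big[(w,z'+A^*z)+(u,B^*z)_U+(f,z)\Big]{\rm d}t=0\qquad\text{for all }z\in C_c^1(I;\D(A^*)).
\]
This is the required equation.
\end{proof}

\end{document}
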